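\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\om}{\omega}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[Continuous eigenfunctions for Bowen potentials]{Continuous eigenfunctions for Bowen potentials and the Gibbs property of quasi-Bernoulli measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the transfer operator of a topologically exact local homeomorphism and a continuous potential has a positive continuous eigenfunction if and only if the iterates of the constant function stay bounded in the projective metric. We also prove a version of this criterion for random maps. It follows that Ruelle's operator theorem holds for expanding maps, with a continuous eigenfunction and uniform convergence, for every potential satisfying Bowen's condition. This answers a question of Walters. We then characterize the quasi-Bernoulli measures that are Gibbs measures of a continuous potential, and we answer in the negative a question of Cuneo on almost additive sequences.
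\end{abstract}

\maketitle

\section{Introduction}

Much of the thermodynamic formalism of expanding maps rests on Ruelle's operator theorem. Given a map $f:M\to M$ and a continuous potential $\phi$, consider the transfer operator
\[
\LL u(x)=\sum_{y\in f^{-1}(x)}e^{\phi(y)}u(y).
\]
The theorem, when it holds, provides a number $\lambda>0$, a probability measure $\nu$ and a positive continuous function $h$ such that
\begin{equation}\label{rpf}
\LL^*\nu=\lambda\nu,\qquad \LL h=\lambda h,\qquad \|\lambda^{-n}\LL^nu-\nu(u)h\|_\infty\to0
\end{equation}
for every continuous $u$. The equilibrium state of $\phi$ is then $h\nu$.

The theorem goes back to Ruelle \cite{Ru68}. Walters \cite{W78} proved it whenever the oscillation of the Birkhoff sum $S_n\phi$ on dynamical balls of length $n$ tends to zero with their radius, uniformly in $n$. This is now called Walters' condition \cite{Bou}. The condition under which Bowen \cite{Bow} proved uniqueness of the equilibrium state is weaker: it asks only that this oscillation be bounded. On a full shift, Bowen's condition holds exactly when $\phi$ has a Gibbs measure.

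Under Bowen's condition, Ruelle \cite{Ru92} and Walters \cite{W01} obtained a bounded measurable eigenfunction and convergence in mean. Walters also obtained uniform convergence when $\LL\one=\one$. His work left open whether the eigenfunction is continuous in general, and hence whether \eqref{rpf} holds. He later showed that Bowen's condition is strictly weaker than his own, and decided when \eqref{rpf} holds for a special family of potentials on two symbols \cite{W07}. Continuous eigenfunctions have since been found for some long-range Ising potentials \cite{JOP}. To our knowledge the general question has remained open.

For random maps, versions of \eqref{rpf} with H\"older potentials were proved by Kifer \cite{Ki} and by Mayer, Skorulski and Urba\'nski \cite{MSU}. Bilbao and Ramos \cite{BR}, building on Castro and Varandas \cite{CV}, treated random non-uniformly expanding maps. They normalize the operators by means of reference measures, iterate the constant function from the remote past, and control these iterates in the projective metric of a cone of H\"older functions. That cone does two jobs. It keeps the iterates at bounded projective distance from each other, and it gives them a common modulus of continuity.

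In this work we follow the scheme of \cite{BR} and show that the first job is enough. A bounded orbit in the projective metric forces the existence of a continuous eigenfunction, with no assumption of expansion and none on the modulus of continuity of the potential. Since Bowen's condition gives such a bound, this answers Walters' question, also for random maps. In place of equicontinuity we apply a maximum principle to the quotient of two semicontinuous envelopes of the iterates. These envelopes are the half-relaxed limits of Barles and Perthame \cite{BP}. The closest results of this kind that we know concern additive equations. They are the theorem of Gottschalk and Hedlund \cite{GH}, its extension to irreducible Markov operators by Kornfeld and Lin \cite{KL}, and Quas' theorem on bounded coboundaries over one-sided shifts \cite{Q}.

Finally, we study a converse problem. Every Gibbs measure on a full shift is quasi-Bernoulli, and the formalism of almost additive sequences \cite{Ba,Mu} produces many quasi-Bernoulli measures. B\'ar\'any, K\"aenm\"aki and Morris \cite{BKM} found some that are not Gibbs for any H\"older potential. Cuneo \cite{Cu} proved that every almost additive sequence is within $o(n)$ of the Birkhoff sums of a continuous potential. He asked whether this potential can be taken to satisfy Bowen's condition when the sequence has bounded variation; see also Holanda and Santana \cite{HS}. A positive answer would make every invariant quasi-Bernoulli measure a Gibbs measure. On one-sided shifts our theorem decides exactly which of these measures are Gibbs, and it yields simple counterexamples. By a separate argument we show that the answer is negative on two-sided shifts too, although $o(n)$ can always be replaced by an error that grows arbitrarily slowly.

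The paper is arranged as follows. Section~\ref{s:main} contains the hypotheses and the statements. Projective metrics and envelopes are recalled in Section~\ref{s:prel}. We construct the reference measures in Section~\ref{s:ref} and the eigenfunctions in Section~\ref{s:transfer}. Sections~\ref{s:gibbs} and~\ref{s:aa} deal with Gibbs measures and almost additive sequences. Examples are collected in the last section.

\section{Setting and main results}\label{s:main}

Let $(M,d)$ be a compact metric space, and let $\theta$ be an invertible measure-preserving transformation of a probability space $(X,\mathbb P)$. To each $\om\in X$ we associate a map $f_\om:M\to M$ and a potential $\phi_\om\in C(M)$, with transfer operator
\[
\LL_\om u(x)=\sum_{y\in f_\om^{-1}(x)}e^{\phi_\om(y)}u(y).
\]
We write
\[
f^n_\om=f_{\theta^{n-1}\om}\circ\dots\circ f_\om,\qquad
\LL^n_\om=\LL_{\theta^{n-1}\om}\cdots\LL_\om,\qquad
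S_n\phi_\om=\sum_{j=0}^{n-1}\phi_{\theta^j\om}\circ f^j_\om .
\]
For $\lambda:X\to(0,\infty)$ we put $\lambda^n_\om=\lambda_\om\cdots\lambda_{\theta^{n-1}\om}$. The \emph{deterministic case} is the one where $X$ is a point, and there we omit $\om$.

\subsection*{Hypotheses on the maps and the potentials}
Our first theorem uses only the following two conditions.
\begin{enumerate}
\item[(I)] Each $f_\om$ is a surjective local homeomorphism, and $\om\mapsto\LL_\om u(x)$ is measurable for all $u\in C(M)$ and $x\in M$.
\item[(II)] For almost every $\om$ and every non-empty open set $U\subset M$ there is $n\ge1$ with $f^n_\om(U)=M$.
\end{enumerate}
Condition (II) is topological exactness. For the second theorem we assume that there are constants $\delta>0$, $0<\kappa<1$ and $N,D,\Phi,V$ such that the following holds for every $\om$.
\begin{enumerate}
\item[(III)] For every $y\in M$, the map $f_\om$ is injective on $B(y,2\delta)$ and has a $\kappa$-Lipschitz inverse branch on $B(f_\om(y),\delta)$ sending $f_\om(y)$ to $y$. Moreover, $f^N_\om(B(y,\delta))=M$ and $\#f_\om^{-1}(y)\le D$.
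\item[(IV)] We have $\|\phi_\om\|_\infty\le\Phi$. For every $n\geq1$, if $d(f^j_\om(y),f^j_\om(y'))<\delta$ for $0\le j<n$, then $|S_n\phi_\om(y)-S_n\phi_\om(y')|\le V$.
\end{enumerate}
In the deterministic case, the validity of (IV) for some $\delta>0$ is \emph{Bowen's condition}.

\subsection*{Statement of results}
We first give a criterion for the existence of continuous eigenfunctions.

\begin{maintheorem}\label{A}
Assume (I) and (II), and let $\lambda:X\to(0,\infty)$ be measurable. The following are equivalent.
\begin{enumerate}
\item[(a)] There is $C\ge1$ such that $C^{-1}\le\LL^n_\om\one/\lambda^n_\om\le C$ for all $n$ and almost every $\om$.
\item[(b)] There is a measurable family of continuous functions $h_\om$, uniformly bounded away from zero and infinity, such that $\LL_\om h_\om=\lambda_\om h_{\theta\om}$ for almost every $\om$.
\end{enumerate}
In the deterministic case, $\LL$ has a positive continuous eigenfunction if and only if
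\[
\sup_{n\ge1}\ \frac{\max\LL^n\one}{\min\LL^n\one}<\infty .
\]
\end{maintheorem}

From this criterion we obtain Ruelle's theorem under Bowen's condition.

\begin{maintheorem}\label{B}
Assume (I), (III) and (IV). The following statements hold for almost every $\om$.
\begin{enumerate}
\item There is a unique family of probability measures $\nu_\om$ and numbers $\lambda_\om>0$ with $\LL_\om^*\nu_{\theta\om}=\lambda_\om\nu_\om$. This family is measurable.
\item There is a unique measurable family of continuous functions $h_\om$ with $\LL_\om h_\om=\lambda_\om h_{\theta\om}$ and $\nu_\om(h_\om)=1$. It is uniformly bounded away from zero and infinity.
\item For every $u\in C(M)$ we have $\|\LL^n_\om u/\lambda^n_\om-\nu_\om(u)h_{\theta^n\om}\|_\infty\to0$.
\end{enumerate}
\end{maintheorem}

The deterministic case answers the question of Walters.

\begin{corollary}\label{walters}
Let $f$ be a positively expansive, topologically exact local homeomorphism of a compact metric space, and let $\phi$ be a continuous potential satisfying Bowen's condition. Then \eqref{rpf} holds with $h$ positive and continuous.
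\end{corollary}

Next let $A$ be a finite alphabet, and let $\sigma$ be the shift on $A^{\mathbb N}$ or $A^{\mathbb Z}$. For a word $w$ of length $|w|=n$, let $[w]$ be the cylinder $\{x:x_0\dots x_{n-1}=w\}$. The symbol $\asymp$ means equality up to a factor bounded away from zero and infinity. A probability measure $\mu$ is \emph{quasi-Bernoulli} if all cylinders have positive measure and $\mu[ww']\asymp\mu[w]\mu[w']$. It is a \emph{Gibbs measure} for $\phi$ if, for some constant $P$ and all $x$ and $n$,
\[
\mu[x_0\dots x_{n-1}]\asymp e^{S_n\phi(x)-nP}.
\]

\begin{maintheorem}\label{C}
An invariant probability measure $\mu$ on $A^{\mathbb N}$ is a Gibbs measure for some continuous potential if and only if it is quasi-Bernoulli and the functions
\[
g_n(x)=\frac{\mu[x_0x_1\dots x_n]}{\mu[x_1\dots x_n]}
\]
converge uniformly.
\end{maintheorem}

Example~\ref{matrices} gives a quasi-Bernoulli measure, defined by three $2\times2$ matrices, for which this convergence fails. Theorem~\ref{C} says nothing about potentials that also depend on the past. These are covered by our last result.

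Given a continuous map $T$ of a compact metric space, a sequence of continuous functions $(F_n)_{n\ge1}$ is \emph{almost additive} with constant $C$ if $\|F_{n+m}-F_n-F_m\circ T^n\|_\infty\le C$ for all $n,m\ge1$.

\begin{maintheorem}\label{D}
\leavevmode
\begin{enumerate}
\item Let $(F_n)$ be almost additive with constant $C$, and let $\gamma_n\ge1$ tend to infinity. There is a continuous $\phi$ with $\|F_n-S_n\phi\|_\infty\le5(C+1)\gamma_n$ for all $n$.
\item On the two-sided full shift on six symbols there is an almost additive sequence $(F_n)$, with $F_n$ depending only on $x_0,\dots,x_{n-1}$, such that
\[
\sup_n\|F_n-S_n\phi\|_\infty=\infty\qquad\text{for every continuous }\phi .
\]
No continuous $\phi$ with Bowen's condition satisfies $\|F_n-S_n\phi\|_\infty=o(n)$. Moreover, this shift has an invariant quasi-Bernoulli measure that is not a Gibbs measure for any continuous potential.
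\end{enumerate}
\end{maintheorem}

\section{Preliminaries}\label{s:prel}

\subsection{Projective metric}
Let $C_+(M)$ be the cone of strictly positive continuous functions. Its projective metric is
\[
\Theta(u,v)=\log\frac{\max(u/v)}{\min(u/v)}.
\]
It is symmetric and satisfies the triangle inequality.

Assume (I), and let $x\in M$ have preimages $y_1,\dots,y_p$ under $f_\om$. By compactness, the preimages of the points near $x$ are given by exactly $p$ continuous inverse branches, one through each $y_i$. Hence $\LL_\om$ preserves $C(M)$ and $C_+(M)$. We apply $\LL_\om$ to arbitrary bounded functions by the same formula. Since $C(M)$ is separable, $\om\mapsto\LL^n_\om u$ is measurable for every $u\in C(M)$.

\subsection{Semicontinuous envelopes}
Let $(u_n)$ be continuous functions with values in $[C^{-1},C]$. Their upper and lower envelopes are
\begin{align*}
u^+(x)&=\lim_{k\to\infty}\ \sup\{u_n(y):n\ge k,\ d(x,y)<1/k\},\\
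u^-(x)&=\lim_{k\to\infty}\ \inf\{u_n(y):n\ge k,\ d(x,y)<1/k\}.
\end{align*}
Thus $u^+(x)$ is the largest, and $u^-(x)$ the smallest, limit of a sequence $u_{n_i}(x_i)$ with $n_i\to\infty$ and $x_i\to x$. The envelopes do not change if the index $n$ is shifted.

\begin{lemma}\label{envelopes}
The function $u^+$ is upper semicontinuous and $u^-$ is lower semicontinuous. The quotient $u^+/u^-$ attains its maximum on a non-empty closed set, and
\begin{equation}\label{maxquot}
\max\frac{u^+}{u^-}=\lim_{k\to\infty}\ \sup\Big\{\frac{u_n(y)}{u_m(z)}:n,m\ge k,\ d(y,z)<1/k\Big\}.
\end{equation}
Under (I), the envelopes of $v_n=\LL_\om u_n$ satisfy $v^+\le\LL_\om u^+$ and $v^-\ge\LL_\om u^-$.
\end{lemma}

\begin{proof}
If $u^+(x)<t$, then for some $k$ the supremum in the definition of $u^+(x)$ is less than $t$, and so $u^+<t$ on $B(x,1/k)$. Hence $u^+$ is upper semicontinuous, and the argument for $u^-$ is symmetric. The quotient is a product of two positive upper semicontinuous functions, so it is upper semicontinuous as well.

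Sequences realizing $u^+(x)$ and $u^-(x)$ give the inequality $\le$ in \eqref{maxquot}. For the reverse inequality, take almost optimal points $y_k,z_k$ and pass to a subsequence along which they converge to a common limit.

Finally, choose $n_i\to\infty$ and $x_i\to x$ with $v_{n_i}(x_i)\to v^+(x)$. Let $\tau_1,\dots,\tau_p$ be the inverse branches of $f_\om$ near $x$. Then
\[
v^+(x)=\lim_i\sum_{j=1}^pe^{\phi_\om(\tau_jx_i)}u_{n_i}(\tau_jx_i)\le\sum_{j=1}^pe^{\phi_\om(\tau_jx)}u^+(\tau_jx)=\LL_\om u^+(x).
\]
The inequality for $v^-$ is proved in the same way.
\end{proof}

\section{Reference measure}\label{s:ref}

We first express Bowen's condition as a bound on projective diameters. The estimate is standard, and we include it for completeness.

\begin{lemma}\label{diameter}
Assume (I), (III) and (IV). Then (II) holds, and there is $K>0$ such that for every $\om$ and every $u\in C_+(M)$,
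\begin{equation}\tag{$\star$}\label{star}
\sup_n\Theta(\LL^n_\om\one,\one)\le K\qquad\text{and}\qquad\limsup_{n\to\infty}\Theta(\LL^n_\om u,\one)\le K .
\end{equation}
\end{lemma}

\begin{proof}
Let $d(x,x')<\delta$ and $f^n_\om(y)=x$. Composing the inverse branches along the orbit of $y$, we find $y'$ with $f^n_\om(y')=x'$ and
\[
d(f^j_\om(y),f^j_\om(y'))<\kappa^{n-j}\delta,\qquad 0\le j\le n .
\]
In particular $f^n_\om(B(y,\kappa^n\delta))\supset B(x,\delta)$. Therefore $f_\om^{n+N}(B(y,\kappa^n\delta))=M$, which gives (II).

The correspondence $y\mapsto y'$ is injective. Indeed, two preimages of $x$ with the same $y'$ have orbits less than $2\delta$ apart up to time $n$, and these orbits meet at time $n$. They coincide by the injectivity in (III).

Let $\varepsilon_n$ be the largest oscillation of $\log u$ between points at distance at most $\kappa^n\delta$. Then $\varepsilon_n\to0$, and (IV) gives
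\[
\LL^n_\om u(x)\le e^{V+\varepsilon_n}\LL^n_\om u(x')\qquad\text{whenever }d(x,x')<\delta .
\]
Let $z$ be a point where $\LL^n_\om u$ is maximal. Every point of $M$ has a preimage in $B(z,\delta)$ under $f^N_{\theta^n\om}$. Hence
\[
e^{-N\Phi-V-\varepsilon_n}\LL^n_\om u(z)\le\LL^{n+N}_\om u\le(De^\Phi)^N\LL^n_\om u(z).
\]
Thus $\Theta(\LL_\om^{n+N}u,\one)\le K+\varepsilon_n$, where $K=V+N(2\Phi+\log D)$. For $u=\one$ we have $\varepsilon_n=0$, and the iterates with $n<N$ are handled by $e^{-\Phi}\le\LL_\om\one\le De^\Phi$.
\end{proof}

The next proof is a form of Birkhoff's principle \cite{Bi} that finite diameter implies contraction.

\begin{proposition}\label{reference}
Assume (I) and \eqref{star}. There is a measurable family of probability measures $\nu_\om$ such that, for every $u\in C(M)$,
\begin{equation}\label{ratio}
\frac{\LL^n_\om u}{\LL^n_\om\one}\longrightarrow\nu_\om(u)\quad\text{uniformly on }M .
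\end{equation}
It is the only family of probability measures satisfying $\LL_\om^*\nu_{\theta\om}=\lambda_\om\nu_\om$ for some numbers $\lambda_\om>0$. The function $\lambda$ is measurable, and $e^{-K}\le\LL^n_\om\one/\lambda^n_\om\le e^K$.
\end{proposition}

\begin{proof}
Let $\alpha_n$ and $\beta_n$ be the minimum and the maximum of $\LL^n_\om u/\LL^n_\om\one$. Since the operators are positive, $\alpha_n$ increases to some $\alpha$ and $\beta_n$ decreases to some $\beta\ge\alpha$. Fix $k\geq1$ and $\varepsilon>0$, and put
\[
v=\LL^k_\om u-(\alpha_k-\varepsilon)\LL^k_\om\one\in C_+(M).
\]
Then
\[
\log\frac{\beta_{n+k}-\alpha_k+\varepsilon}{\alpha_{n+k}-\alpha_k+\varepsilon}
=\Theta(\LL^n_{\theta^k\om}v,\LL^{n+k}_\om\one)\le\Theta(\LL^n_{\theta^k\om}v,\one)+K .
\]
Letting $n\to\infty$ we obtain $\beta-\alpha_k+\varepsilon\le e^{2K}(\alpha-\alpha_k+\varepsilon)$. Now let $k\to\infty$ and $\varepsilon\to0$ to conclude that $\alpha=\beta$.

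The common value is a positive linear functional of $u$, equals $1$ at $u=\one$, and is measurable in $\om$. This defines $\nu_\om$ and proves \eqref{ratio}. Put $\lambda_\om=\nu_{\theta\om}(\LL_\om\one)$. By \eqref{ratio},
\[
\nu_{\theta\om}(\LL_\om u)=\lim_n\frac{\LL^{n+1}_\om u}{\LL^{n+1}_\om\one}\cdot\frac{\LL^n_{\theta\om}(\LL_\om\one)}{\LL^n_{\theta\om}\one}=\nu_\om(u)\lambda_\om .
\]
If $\nu'$ is another family with this property, then
\[
\nu'_\om(u)=\frac{\nu'_{\theta^n\om}(\LL^n_\om u)}{\nu'_{\theta^n\om}(\LL^n_\om\one)}\in[\alpha_n,\beta_n]
\]
for all $n$, so $\nu'=\nu$. The last assertion follows from $\nu_{\theta^n\om}(\LL^n_\om\one)=\lambda^n_\om$ and the first inequality in \eqref{star}.
\end{proof}

\section{Transfer operator}\label{s:transfer}

Here we prove Theorems~\ref{A} and~\ref{B}. We write $\hat\LL_\om=\lambda_\om^{-1}\LL_\om$ for the normalized operator.

\subsection{Invariant family}

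\begin{proof}[Proof of Theorem~\ref{A}]
Suppose that (b) holds with $C^{-1}\le h_\om\le C$. Applying $\hat\LL^n_\om$ to $C^{-1}h_\om\le\one\le Ch_\om$ gives (a) with constant $C^2$.

Now assume (a). We work on a $\theta$-invariant set of full measure where (a) and (II) hold. As in \cite{BR}, consider the functions
\[
u_{n,\om}=\hat\LL^n_{\theta^{-n}\om}\one .
\]
They take values in $[C^{-1},C]$ and satisfy $\hat\LL_\om u_{n,\om}=u_{n+1,\theta\om}$. Let $u^+_\om$ and $u^-_\om$ be their envelopes, and put
\[
R(\om)=\max\frac{u^+_\om}{u^-_\om}\in[1,C^2],\qquad Z_\om=\{x\in M:u^+_\om(x)=R(\om)u^-_\om(x)\}.
\]
By Lemma~\ref{envelopes}, the set $Z_\om$ is closed and non-empty. The suprema in \eqref{maxquot} and in the definition of $u_\om^+$ may be taken over a countable dense subset of $M$. Hence $R$ is measurable, and so is $\om\mapsto u^+_\om(x)$ for each $x$.

The same lemma gives, at every point of $M$,
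\begin{equation}\label{chain}
u^+_{\theta\om}\ \le\ \hat\LL_\om u^+_\om\ \le\ R(\om)\,\hat\LL_\om u^-_\om\ \le\ R(\om)\,u^-_{\theta\om}.
\end{equation}
Thus $R\circ\theta\le R$. These two bounded functions have the same integral, so they are equal almost everywhere. We pass to a smaller invariant set of full measure on which $R\circ\theta=R$.

Let $x\in Z_{\theta\om}$. The two ends of \eqref{chain} agree at $x$, so all three inequalities are equalities there. The middle one reads
\[
\sum_{y\in f_\om^{-1}(x)}e^{\phi_\om(y)}\big(R(\om)u^-_\om(y)-u^+_\om(y)\big)=0 .
\]
Each term is non-negative, so each term vanishes. This shows that $f_\om^{-1}(Z_{\theta\om})\subset Z_\om$. By induction,
\[
f^n_\om(M\setminus Z_\om)\cap Z_{\theta^n\om}=\emptyset\qquad\text{for all }n\ge1 .
\]
The set $M\setminus Z_\om$ is open and $Z_{\theta^n\om}$ is non-empty, so (II) forces $Z_\om=M$.

We have proved that $u^+_\om=R(\om)u^-_\om$ on all of $M$. The left side is upper semicontinuous and the right side is lower semicontinuous. Therefore $h_\om:=u^+_\om$ is continuous. It takes values in $[C^{-1},C]$ and depends measurably on $\om$. Since $Z_{\theta\om}=M$, the inequalities in \eqref{chain} are equalities everywhere, and the first of them gives $\hat\LL_\om h_\om=h_{\theta\om}$. This proves (b).

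In the deterministic case, the Schauder--Tychonoff theorem applied to $\nu\mapsto\LL^*\nu/\nu(\LL\one)$ gives a probability measure with $\LL^*\nu=\lambda\nu$ and $\lambda>0$. Then $\min\LL^n\one\le\lambda^n\le\max\LL^n\one$. So a bound on $\max\LL^n\one/\min\LL^n\one$ implies (a), and hence (b). The converse follows from the implication from (b) to (a).
\end{proof}

\begin{remark}
In the deterministic case, (II) served only to exclude a closed set $Z\ne\emptyset,M$ with $f^{-1}(Z)\subset Z$. The proof therefore applies also to minimal homeomorphisms. For these, with $\lambda=1$, it recovers the theorem of Gottschalk and Hedlund.
\end{remark}

\subsection{Uniform convergence}

\begin{proof}[Proof of Theorem~\ref{B}]
Lemma~\ref{diameter} and Proposition~\ref{reference} give item (1), together with (II) and condition (a) of Theorem~\ref{A}. Let $h_\om$ be the family provided by that theorem. We have
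\[
\nu_{\theta\om}(h_{\theta\om})=\nu_{\theta\om}(\hat\LL_\om h_\om)=\nu_\om(h_\om).
\]
So we may divide by this invariant function, which is bounded away from zero and infinity, and assume that $\nu_\om(h_\om)=1$.

Applying \eqref{ratio} to $u$ and to $h_\om$, we obtain
\[
\frac{\hat\LL^n_\om u}{h_{\theta^n\om}}=\frac{\LL^n_\om u}{\LL^n_\om\one}\cdot\frac{\LL^n_\om\one}{\LL^n_\om h_\om}\longrightarrow\nu_\om(u)
\]
uniformly on $M$. Since the family $h$ is uniformly bounded, this proves (3).

If $h'$ is another family as in (2), then (3) with $u=h'_\om$ shows that $\|h'_{\theta^n\om}-h_{\theta^n\om}\|_\infty\to0$ almost surely. By Poincar\'e recurrence, $h'_\om=h_\om$ for almost every $\om$.
\end{proof}

\begin{remark}
The proof used only (I), (II) and \eqref{star}. Conversely, (2) and (3) imply \eqref{star} almost everywhere, for a suitable $K$. For topologically exact local homeomorphisms, expanding or not, \eqref{star} is thus necessary and sufficient for the conclusions of Theorem~\ref{B}.
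\end{remark}

\begin{proof}[Proof of Corollary~\ref{walters}]
By Reddy's theorem \cite{Re}, a positively expansive map of a compact metric space admits a compatible metric and constants $\eta>0$, $\kappa<1$ such that $d(x,y)\le\kappa\,d(f(x),f(y))$ whenever $d(x,y)\le2\eta$. Since $f$ is open and $M$ is compact, $f(B(y,\eta))\supset B(f(y),\delta)$ for all $y$ when $\delta$ is small. Taking also $2\delta\le\eta$, we obtain the injectivity and the inverse branches required in (III). Exactness and compactness provide $N$ and $D$.

Compatible metrics on $M$ are uniformly equivalent, so (IV) holds in the new metric after decreasing $\delta$. Now apply Theorem~\ref{B}.
\end{proof}

\section{Gibbs measures}\label{s:gibbs}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that $\mu$ is a Gibbs measure for a continuous $\phi$. Subtracting a constant from $\phi$, we assume that $P=0$. The identity $S_{n+m}\phi=S_n\phi+S_m\phi\circ\sigma^n$ shows that $\mu$ is quasi-Bernoulli. The Gibbs property also bounds the oscillation of $S_n\phi$ on cylinders of length $n$, so $\phi$ satisfies Bowen's condition. Let $\lambda$, $\nu$ and $h$ be given by Corollary~\ref{walters}.

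For a word $w$ of length $n$,
\[
\nu[w]=\lambda^{-n}\int e^{S_n\phi(wx)}\,d\nu(x)\asymp\lambda^{-n}\mu[w].
\]
Summing over $w$ shows that $\lambda=1$. Hence $\mu=\rho\nu$ for some bounded density $\rho$.

The operator $\LL$ does not increase the norm of $L^1(\nu)$, in which continuous functions are dense. So \eqref{rpf} implies that $\LL^n\rho\to h$ in $L^1(\nu)$. For continuous $u$, the invariance of $\mu$ gives
\[
\int u\,d\mu=\int(u\circ\sigma^n)\rho\,d\nu=\int u\,\LL^n\rho\,d\nu\longrightarrow\int uh\,d\nu .
\]
Thus $\mu=h\nu$.

The function $g=e^\phi h/(h\circ\sigma)$ is continuous because $h$ is positive and continuous. For each letter $a$ and each word $w$,
\[
\mu[aw]=\int_{[w]}e^{\phi(ax)}h(ax)\,d\nu(x)=\int_{[w]}g(ax)\,d\mu(x).
\]
So $g_n(x)$ is an average of $g$ over the cylinder $[x_0\dots x_n]$, and $g_n\to g$ uniformly.

Conversely, suppose that $\mu$ is quasi-Bernoulli and that $g_n\to g$ uniformly. The functions $g_n$ are continuous and uniformly bounded away from zero, so $\phi=\log g$ is continuous. Moreover,
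\[
e^{S_n\phi(x)}=\lim_{m\to\infty}\frac{\mu[x_0\dots x_m]}{\mu[x_n\dots x_m]}\asymp\mu[x_0\dots x_{n-1}].\qedhere
\]
\end{proof}

\section{Almost additive sequences}\label{s:aa}

This section contains the proof of Theorem~\ref{D}. It does not use transfer operators.

\subsection{Slowly growing errors}
We prove item (1). As in \cite{Cu}, we correct successive approximations by coboundaries. The additional point is to keep these coboundaries uniformly bounded. Put $B=C+1$.

We claim that for each $L$ there is a continuous $\psi$ with $\|S_n\psi-F_n\|_\infty\le B$ for all $n\le L$. Let $v_m=F_{m+1}-F_m\circ T$, so that $\|v_m\|_\infty\le\|F_1\|_\infty+C$. The sum
\[
\sum_{j=0}^{n-1}v_{m+n-1-j}\circ T^j=F_{m+n}-F_m\circ T^n
\]
is within $C$ of $F_n$. Take $\psi=\frac1J\sum_{m=1}^Jv_m$, and average the last identity over $1\le m\le J$. Shifting the range of $m$ by at most $n$ in each of the $n$ terms, we get
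\[
\|S_n\psi-F_n\|_\infty\le C+2n^2(\|F_1\|_\infty+C)/J .
\]
The claim follows by taking $J$ large.

Choose integers $L_k\geq1$ with $L_{k+1}\ge2L_k$ and $\gamma_n\ge k+1$ for all $n>L_k$. Let $\psi_k$ be given by the claim for $L=L_k$, and put $\chi_k=\psi_{k+1}-\psi_k$. Then $\|S_n\chi_k\|_\infty\le2B$ for $n\le L_k$. Define
\[
e_k=\frac{S_{L_k}\chi_k}{L_k},\qquad b_k=\frac1{L_k}\sum_{j=1}^{L_k-1}S_j\chi_k .
\]
We have $\|e_k\|_\infty\le2B/L_k$, $\|b_k\|_\infty\le2B$ and $\chi_k-e_k=b_k-b_k\circ T$. So $\phi=\psi_1+\sum_{k\ge1}e_k$ is continuous, and for every $p\geq 1$,
\[
\phi=\psi_p-\sum_{k<p}(b_k-b_k\circ T)+\sum_{k\ge p}e_k .
\]
Given $n$, let $p$ be the least index with $n\le L_p$. Then $p\le\gamma_n$, and
\[
\|S_n\phi-F_n\|_\infty\le B+4B(p-1)+2B\sum_{k\ge p}\frac n{L_k}\le5Bp\le5B\gamma_n .
\]

\subsection{Construction of the sequence}
Let $A=\{0,c,a_+,a_-,b_+,b_-\}$. Let $\mathcal T$ be the smallest set of words that contains $0^k$ for all $k\ge0$, and that contains
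\[
0^k\,a_\varepsilon\,U\,c\,U'\,b_\varepsilon\,0^l
\]
whenever $U,U'\in\mathcal T$, $k,l\ge0$ and $\varepsilon=\pm1$. The set $\mathcal T$ is closed under adding zeros at either end.

Each letter $c$ in a word of $\mathcal T$ comes with a pair $a_\varepsilon,b_\varepsilon$. We call these its \emph{brackets}, $\varepsilon$ its \emph{sign}, and the segment from one bracket to the other its \emph{span}. Two spans are either disjoint or nested. In the nested case, the inner span does not contain the letter $c$ of the outer one.

The brackets can be found by counting. Reading leftwards from $c$, its opening bracket is the first letter at which more letters $a_\pm$ than letters $b_\pm$ have been read. The symmetric rule locates the closing bracket.

Let $\mathcal S$ be the set of non-empty subwords, made of consecutive letters, of the words in $\mathcal T$. For $s\in\mathcal S$, let $q_0(s)$ be the sum of the signs of those letters $c$ of $s$ that have at least one bracket in $s$. By the counting rule, $q_0(s)$ depends only on $s$.

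\begin{lemma}\label{signs}
Consider an occurrence of $s$ in a word of $\mathcal T$, and let $t$ be the sum of the signs of all the letters $c$ in this occurrence. Then $|q_0(s)-t|\le1$.
\end{lemma}

\begin{proof}
A letter $c$ is omitted from $q_0(s)$ only if its span contains the whole occurrence. Two such letters would have nested spans, and the inner span would contain both letters. This is impossible.
\end{proof}

Since $t$ is additive, it follows that
\begin{equation}\label{defect}
|q_0(ss')-q_0(s)-q_0(s')|\le3\qquad\text{whenever }ss'\in\mathcal S .
\end{equation}
We extend $q_0$ to all words by optimizing over decompositions, in the spirit of the counting functions of Epstein and Fujiwara \cite{EF}. Every letter belongs to $\mathcal S$, so for each non-empty word $w$ we may define
\[
q(w)=\max\Big\{\sum_{i=1}^k\big(q_0(s_i)-3\big):w=s_1\dots s_k,\ s_i\in\mathcal S\Big\}.
\]
By \eqref{defect}, splitting a piece in two changes the sum by an amount in $[-6,0]$. Hence $q=q_0-3$ on $\mathcal S$, and for all non-empty words $w,w'$,
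\begin{equation}\label{quasi}
q(w)+q(w')\le q(ww')\le q(w)+q(w')+6 .
\end{equation}
Therefore $F_n(x)=q(x_0\dots x_{n-1})$ is almost additive on $A^{\mathbb Z}$, with constant $6$.

\subsection{Bounded errors are impossible}
The sign of a letter $c$ can be recorded arbitrarily far from it, where a continuous potential cannot detect it. We show that the resulting errors add up over different scales.

\begin{proposition}\label{unbounded}
For every continuous $\phi:A^{\mathbb Z}\to\mathbb R$ we have $\sup_n\|F_n-S_n\phi\|_\infty=\infty$.
\end{proposition}

\begin{proof}
For $W\in\mathcal T$, let $x^W$ be the sequence with $W$ in positions $0,\dots,|W|-1$ and zeros elsewhere. For $0\le p\le|W|$, let $t_W(p)$ be the sum of the signs of the letters $c$ among the first $p$ letters of $W$. Put
\[
E_W(p)=S_p\phi(x^W)-t_W(p),\qquad \osc(W)=\max E_W-\min E_W .
\]
Lemma~\ref{signs} and the identity $q=q_0-3$ on $\mathcal S$ give
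\[
\osc(W)\le\sup_n\|F_n-S_n\phi\|_\infty+4 .
\]
It is therefore enough to find, for each $W\in\mathcal T$, a word $W'\in\mathcal T$ with $\osc(W')\ge\osc(W)+\frac58$.

Let $\var_k\phi=\sup\{|\phi(x)-\phi(y)|:x_i=y_i\text{ for }|i|\le k\}$, which tends to zero. Choose $m$ with $|W|\var_m\phi\le\frac14$, and put
\[
Y=0^mW0^m\,c\,0^mW0^m .
\]
Then choose $n$ with $|Y|\var_n\phi\le\frac14$, and for $\varepsilon=\pm1$ put
\[
W_\varepsilon=a_\varepsilon\,0^nY0^n\,b_\varepsilon\in\mathcal T .
\]
The two copies of $W$ in $W_\varepsilon$ begin at positions $i_1<i_2$ that do not depend on $\varepsilon$. For $0\le p,p'\le|W|$ define
\[
\Delta_\varepsilon(p,p')=E_{W_\varepsilon}(i_2+p')-E_{W_\varepsilon}(i_1+p).
\]

Let $p^+$ and $p^-$ be points where $E_W$ is maximal and minimal, respectively. The signs inside each copy of $W$ are the same as in $W$. By the choice of $m$,
\[
E_{W_+}(i_j+p^+)-E_{W_+}(i_j+p^-)\ge\osc(W)-\tfrac14,\qquad j=1,2 .
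\]
Adding these two inequalities, we get
\begin{equation}\label{first}
\Delta_+(p^-,p^+)-\Delta_+(p^+,p^-)\ge2\osc(W)-\tfrac12 .
\end{equation}

The segment from position $i_1+p^-$ to position $i_2+p^+-1$ lies in $Y$ and contains its central letter $c$. When we pass from $W_+$ to $W_-$, the sign of this letter changes from $+1$ to $-1$, and no other sign changes. By the choice of $n$, the sum of $\phi$ along the segment changes by at most $\frac14$. Hence
\begin{equation}\label{second}
\Delta_-(p^-,p^+)\ge\Delta_+(p^-,p^+)+\tfrac74 .
\end{equation}
Combining \eqref{first} and \eqref{second},
\[
\osc(W_-)+\osc(W_+)\ge\Delta_-(p^-,p^+)-\Delta_+(p^+,p^-)\ge2\osc(W)+\tfrac54 .
\]
So one of $W_+$ and $W_-$ can be taken as $W'$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{D}]
Suppose that $\phi$ satisfies Bowen's condition and that $G_n=F_n-S_n\phi$ has $\|G_n\|_\infty=o(n)$. Discarding a bounded number of terms at each end of the Birkhoff sum, we see that the oscillation of $S_n\phi$ on the cylinders $[w]$ with $|w|=n$ is bounded by a constant $V'$.

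If $\sigma^nx=x$, then \eqref{quasi} gives $|G_{kn}(x)-kG_n(x)|\le6k$. Dividing by $k$ and letting $k\to\infty$, we obtain $|G_n(x)|\le6$. Each cylinder of length $n$ contains such a point. Hence $\|G_n\|_\infty\le6+V'$ for all $n$, contrary to Proposition~\ref{unbounded}.

It remains to construct the measure, which we do in the usual way \cite{Ba,Mu}. By \eqref{quasi}, the sums $Q_n=\sum_{|w|=n}e^{q(w)}$ satisfy $Q_nQ_m\le Q_{n+m}\le e^6Q_nQ_m$. So $Q_n\asymp e^{nP}$ for some $P$. Let $\eta_n$ be a probability measure with $\eta_n[w]=e^{q(w)}/Q_n$ for $|w|=n$. Again by \eqref{quasi},
\[
\eta_n(\sigma^{-j}[w])\asymp e^{q(w)-|w|P}\qquad\text{uniformly for }0\le j\le n-|w| .
\]
Any accumulation point $\mu$ of $\frac1n\sum_{j<n}\sigma^j_*\eta_n$ is invariant and satisfies $\mu[w]\asymp e^{q(w)-|w|P}$. Thus $\mu$ is quasi-Bernoulli. If it were a Gibbs measure for a continuous $\phi$, then $F_n-S_n(\phi+\text{const})$ would be uniformly bounded for a suitable constant. Proposition~\ref{unbounded} excludes this.
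\end{proof}

\section{Applications}

We begin with potentials that satisfy Bowen's condition but not Walters' condition.

\begin{example}
On $\{0,1\}^{\mathbb N}$, put $\phi=\sin\sqrt{k+1}-\sin\sqrt k$ on $[0^k1]$ for $k\ge0$, and $\phi(0^\infty)=0$. This continuous potential belongs to the family studied in \cite{W07}.

For two points in a cylinder of length $n$, the terms of $S_n\phi$ can differ only along the final run of zeros of the corresponding word. There the sums telescope, so the oscillation is at most $4$ and Bowen's condition holds. On the other hand, for $y\in[0^{n+p}1]$,
\[
S_n\phi(y)-S_n\phi(0^\infty)=\sin\sqrt{n+p+1}-\sin\sqrt{p+1}.
\]
For every $p$, the supremum over $n$ of the absolute value of this difference is at least $1$. So Walters' condition fails.

Both conclusions persist if we add any H\"older potential $\psi$, and Corollary~\ref{walters} applies to $\phi+\psi$. Likewise, Theorem~\ref{B} applies to $\phi+\psi_\om$ for any measurable family $\psi_\om$ that is bounded in a H\"older norm.
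\end{example}

The second example needs neither expansion nor bounded distortion.

\begin{example}
Let $f$ be a topologically exact $C^1$ local diffeomorphism of a closed Riemannian manifold. Suppose that $f$ has an invariant density $\rho$ with $C^{-1}\le\rho\le C$ almost everywhere. For $\phi=-\log|\det Df|$ we have $\LL\rho=\rho$ almost everywhere. Hence $C^{-2}\le\LL^n\one\le C^2$ almost everywhere, and then everywhere by continuity.

By Theorem~\ref{A}, the map $f$ has a positive continuous invariant density $h$, which we normalize to have integral one. If $\rho$ defines an ergodic probability measure, then $\rho=h$ almost everywhere. On the circle, integrating $h$ gives a $C^1$ conjugacy between $f$ and a map that preserves Lebesgue measure.
\end{example}

Our last example is of the type used in \cite{BKM} to exclude H\"older potentials. Theorem~\ref{C} excludes all continuous ones.

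\begin{example}\label{matrices}
Consider the symmetric matrices
\[
A_0=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad A_1=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad A_2=\begin{pmatrix}2&1\\1&2\end{pmatrix}.
\]
Let $r$ be the positive unit eigenvector of $A_0+A_1+A_2$, with eigenvalue $\varrho$. Writing $A_w=A_{w_0}\cdots A_{w_{n-1}}$, the formula
\[
\mu[w]=\varrho^{-|w|}\langle r,A_wr\rangle
\]
defines an invariant probability measure on $\{0,1,2\}^{\mathbb N}$, and $\mu[w]\asymp\varrho^{-|w|}\|A_w\|$.

All the vectors $A_wr$ and $A_w^{\mathsf T}r$ lie in the cone spanned by $r$ and the columns of $A_1$ and $A_2$. On this cone $\langle y,z\rangle\asymp|y||z|$. It follows that $\mu$ is quasi-Bernoulli.

The matrices $A_1$ and $A_2$ have no common eigenvector, so $A_ar$ is not parallel to $r$ for some $a\in\{1,2\}$. For every $n\geq 1$ we have
\[
\frac{\mu[a0^n]}{\mu[0^n]}=\frac{\langle r,A_ar\rangle}{\varrho},\qquad
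\frac{\mu[a0^na]}{\mu[0^na]}=\frac{|A_ar|^2}{\varrho\,\langle r,A_ar\rangle}.
\]
These two constants differ, by the strict Cauchy--Schwarz inequality. If $g_n$ converged uniformly to a function $g$, both would equal $g(a0^\infty)$. By Theorem~\ref{C}, the measure $\mu$ is not a Gibbs measure for any continuous potential on $\{0,1,2\}^{\mathbb N}$. In particular, $\log\|A_{x_0}\cdots A_{x_{n-1}}\|$ is not at bounded distance from the Birkhoff sums of any continuous function on this space.
\end{example}

\end{document}
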